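# A tight (3/2 + ε)-approximation for Strip Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed ε > 0 we give a polynomial-time (3/2 + ε)-approximation for two-dimensional geometric Strip Packing. The best previous ratio was 5/3 + ε. No ratio below 3/2 is possible unless P = NP.

## 1. Introduction

In Strip Packing we are given rectangles of width at most 1. We must place them, without overlap or rotation, in a strip of width 1 so that the height used is minimum. A reduction from Partition rules out every ratio below 3/2 unless P = NP.

The known ratios have been 3 [1], 2.7 [2], 2.5 [3], 2 [4, 5], 1.9396 [6], and finally 5/3 + ε, due to Harren, Jansen, Prädel and van Stee in 2011 [7]. Whether 3/2 is the true threshold has remained open.

The threshold is known for several variants. Gálvez, Grandoni, Jabal Ameli and Khodamoradi [8] studied Demand Strip Packing, where rectangles may be sliced vertically. They, and independently Deppert et al. [9], obtained 5/3 + ε. Eberle, Hommelsheim, Rau and Walzer [10] improved this to 3/2 + ε and left the geometric problem open. The ratio 3/2 + ε is also known for skewed instances [11] and for guillotine packings [12]. We settle the original problem.

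**Theorem 1.** For every fixed ε > 0, Strip Packing has a deterministic polynomial-time (3/2 + ε)-approximation algorithm.

**Approach.** Known algorithms pack everything except a set of tiny area. The difficulty is that this set may contain thin items taller than OPT/2. We prove that such items can be glued, in an arbitrary way, into a constant number of bundles. The glued instance still fits in height (3/2 + O(ε))OPT, with a thin slot of height OPT/2 to spare. One call to a knapsack approximation scheme then finds the packing. The running time is polynomial, but its dependence on ε is very large.

Reserving a slot for leftovers is an idea from [7], also used in [9, 10]. Distinguishing the items that lie between tall items from those that pass over or under them comes from the mountain–valley argument of [8]. Section 3 uses standard column configurations, as in [13]. The structure theorem below and the repackings of Sections 4–8 are new.

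We use two published tools.

* **NFDH** [2]. Rectangles of total area A and height at most h can be packed efficiently, in shelves, into a strip of width W and height h + 2A/W, provided each has width at most W.
* **Jansen and Solis-Oba** [14]; see also [15, Appendix F]. Fix δ > 0. Given rectangles with profits and a 1 × B box, one can in polynomial time pack into the 1 × (1 + δ)B box a subset whose profit is at least 1 − δ times the optimum for the 1 × B box.

## 2. The structure theorem and the algorithm

Assume that ε ≤ 1/100 and that 1/ε is an even integer. Consider items that fit in the unit square. An item is *tall* if its height h exceeds 1/2, and *ordinary* otherwise. The *class* of a tall item is ε⌈h/ε⌉, so there are at most 1/(2ε) classes.

Given γ > 0, partition the tall items of width at most γ into *bundles*. Each bundle consists of items of one class, placed side by side, and has width at most 2γ. A *piece* is a bundle or a tall item wider than γ. We regard a piece as a rectangle whose height is its class.

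**Theorem 2.** There is a computable γ = γ(ε) > 0 with the following property. Suppose the items fit in the unit square, and form the bundles in any way. Then the pieces, the ordinary items and one *spare* γ × 1/2 rectangle fit in a 1 × (3/2 + 23ε) box.

**Proof of Theorem 1 from Theorem 2.** NFDH approximates OPT within a factor 3. By trying O(1/ε) values we may therefore assume that heights are scaled so that 1/(1 + ε) ≤ OPT ≤ 1. We return the best complete packing found.

Form bundles greedily, so that all but one in each class have width at least γ. The tall items have total width at most 1, so there are at most p = 1/γ + 1/ε pieces. Give each piece and the spare rectangle profit 1. Give each ordinary item its area as profit.

Apply [14] with B = 3/2 + 23ε and δ = εγ/(p + 2). By Theorem 2, the unpacked profit is at most εγ < 1. Hence all pieces and the spare rectangle are packed, and the unpacked ordinary items have area at most εγ.

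Those of height more than ε have total width at most γ, so they fit inside the spare rectangle. The others go on top, in height 3ε, by NFDH. The total height is at most (1 + ε)B + 3ε ≤ (3/2 + 30ε)OPT. Rescale ε. ∎

The rest of the paper proves Theorem 2. This is an existence statement, so no further step needs to be efficient.

**Notation.** A placed rectangle i has width w(i), height h(i), and coordinates left(i), right(i), bot(i), top(i). It *crosses* x if left(i) < x < right(i). Two rectangles *x-overlap* if their open x-ranges intersect. Statements that a rectangle meets or lies in an interval refer to its x-range.

A rectangle is *lower* if it lies in the lower half of the packing, *upper* if it lies in the upper half, and *middle* otherwise. Middle rectangles have disjoint x-ranges, and tall items are middle.

## 3. Reduction to a model packing

### 3.1 Posts and needles

We first put almost all pieces into a bounded number of rectangles, called posts. The room owed to the remaining pieces is scattered over much thinner placeholders, called needles.

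**Lemma 3.** For each ν ∈ (0, ε] there is φ(ν) ∈ (0, ν), depending only on ε and ν, such that the following holds. Take a packing in the unit square and any pieces formed with γ ≤ φ(ν). Then there are an integer K ≥ 1 and numbers ρ, λ with

Kρ ≤ ν/100 and φ(ν) ≤ λ ≤ ρ/10.

We can set aside ordinary items that fit in a 1 × 3ε box. We can also set aside *debris*: ordinary items of width at most ρ and total area at most Kρ. The other ordinary items, together with *posts* and *needles*, have a packing in a 1 × (1 + 12ε) box with these properties.

1. Every post and needle has a class c and height c + 6ε.
2. There are at most K posts. Each is wider than 10λ, and its width is exactly filled by pieces of its class.
3. The needles have total width at most λ. In each class, their total width equals that of the *loose* pieces, meaning the pieces that are in no post.
4. A retained ordinary item wider than ρ keeps its x-range. It is middle if and only if it was middle before. In that case the total width of each class on either side of it is unchanged.

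**Proof.** Let η = 1/⌈100C/ν⌉, where the integer C = C(ε) is fixed below. By averaging, choose ρ among η², η³, …, η^(1/η+1) so that the items with width in (ρ, ρ/η] have area at most η. Set aside those of height at most ε. They fit in height 3ε by NFDH. At most η/(ερ) items with width in this range remain.

Call an item *wide* if it is wider than ρ, and *narrow* otherwise. Any union of x-ranges of wide items has at most 2η/(ερ) components. The same bound holds for the number of wide middle items.

*Cells.* Choose the following breakpoints:

* 0, 1, and the ends of all wide middle items;
* for each multiple z of ε in [0, 1], the ends of the components of the union of the x-ranges of wide lower items with top > z;
* likewise for wide upper items with bot < z.

If a narrow tall item crosses a breakpoint, add its ends as breakpoints too. Call these tall items and the wide middle items *fixed*. Move to the debris every narrow ordinary item that crosses a breakpoint.

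The breakpoints define O(η/(ε²ρ)) intervals, called cells. Each cell either lies in the x-range of a fixed item or is *free* of fixed items.

Consider a free cell. Round the highest top of a wide lower item meeting it up to a multiple y⁻ of ε; take y⁻ = 0 if there is no such item. If y⁻ > 0, the whole cell is covered by wide items with top in (y⁻ − ε, y⁻]. Define y⁺ symmetrically from the upper items.

Call a narrow item in the cell *central* if it has top > y⁻ and bot < y⁺. Central items lie between the heights y⁻ − ε and y⁺ + ε. Take them out. Move all remaining upper items up by 12ε and all fixed ordinary items up by 6ε. Extend each fixed tall item upward to height c + 6ε, where c is its class. Each free cell is now empty between the heights y⁻ and y⁺ + 12ε.

*Containers.* For each vertical line in a free cell, list slots for the central items that it used to meet:

* for a tall item of class c, a slot of height c + 6ε;
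* for each ordinary item of height more than ε², a slot of that height rounded up to a multiple of ε³;
* for the remaining *tiny* items, of total height s, exactly ⌈s/(ε − ε²)⌉ slots of height ε.

The slots are at most 10ε higher in total than the items, so they fit in the empty range. The number of possible lists, and their length, are bounded in terms of ε.

Within each cell, reorder the lines so that equal lists are consecutive and lists with the same tall class are consecutive. Put the tall slot at the bottom. The slots now form O_ε(1) rectangular containers per cell. There is one tall container for each class present, and it holds exactly that cell's tall items of that class. Regard each fixed tall item as a tall container too.

Sort all tiny items by decreasing width and form columns of height at most ε by next fit. Every column but the last has height more than ε − ε². So the columns after the first have total width at most area(tiny)/(ε − ε²). Put the first column in the debris, and treat the others as items of height ε.

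For each rounded height, the ordinary containers now have at least the total width of the items. Line the items up along the containers, and put any item cut by a container boundary in the debris. This loses at most one item per container.

Choose C so that K = Cη/ρ exceeds the total number of breakpoints and containers. Then Kρ ≤ ν/100, and the debris has area at most Kρ.

*Posts.* In each tall container keep the items wider than γ. Refill the rest greedily with the given bundles of its class. Each container is left with unfilled width less than 2γ. In each class, the total unfilled width equals the width of the unused bundles.

Among the K + 1 numbers (ρ/10)(20K)^(−i), for 0 ≤ i ≤ K, choose λ so that no filled part has width in (λ/(2K), 10λ]. The filled parts wider than 10λ are the posts. All other filled parts and all unfilled parts are the needles.

Let φ(ν) be the least value of λ/(4K) over the finitely many possible choices. The needles then have total width at most λ/2 + 2γK ≤ λ. ∎

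### 3.2 Choosing the scale

Write Λ = 3ν/ε and I(ν) = [φ(ν), 4Λ). Along any sequence obtained by iterating ν ↦ εφ(ν)/12, the intervals I(ν) are pairwise disjoint.

Start with a packing in the unit square. Set aside the middle items of height at most ε, which fit in one row. Let N be 1 minus the total width of the tall items. Take the first 1/ε terms of the sequence starting at ν = ε, and let ω be the least value of φ on them.

**Dense case: N < ω.** Choose one of these terms ν so that no class has total width in I(ν).

**Non-dense case: N ≥ ω.** Use the sequence starting at εω/300, so that Λ ≤ ω/100. Consider the following numbers, as far as they are defined. There are at most 1/ε + 1 of them.

* **(i)** The total width of each class on each side of the widest ordinary middle item.
* **(ii)** 1 minus the total width of the two widest ordinary middle items.

Call an item *broad* if its width is at least ω/10. The broad items have total height at most 10/ω. Each has one distance to each of the two walls x = 0 and x = 1.

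Hence, among the first ⌈1/ε + 2 + 20/(εω)⌉ terms, there is a ν with two properties. No number (i) or (ii) lies in I(ν), and the broad items with a wall distance in I(ν) have total height at most ε. Set these broad items aside. None of them is middle.

In both cases ν belongs to a finite set that depends only on ε. Define γ as the least value of φ on this set.

Apply Lemma 3 and rescale the height 1 + 12ε to 1. Call the result the *model*. Ordinary items and the spare rectangle now have height at most 1/2 − ε. Posts and needles have height more than 1/2. Give each loose piece the height of the needles of its class. In the non-dense case we have:

**(W)** The distance from a broad ordinary item to either wall is less than λ or at least 4Λ.

### 3.3 What remains to be shown

Let S ≤ λ be the total width of the needles, and let S(h) be the total width of those of height at least h. We will use this fact repeatedly:

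**(N)** A lower item that x-overlaps a needle of height at least h has top ≤ 1 − h.

Remove the needles, but remember their positions. A *gap* is the interval between two consecutive posts or walls. It is *small* if its length is at most 10λ, and *large* otherwise.

Add to the debris the spare rectangle and every ordinary item that lies in one of these intervals:

* a small gap;
* the first or last subinterval of length λ of a large gap;
* [0, λ] or [1 − λ, 1].

Section 6 will clear one more interval of length at most λ. Even then, all debris has width at most ρ and total area at most 5Kρ.

A **solution** is a packing, in a 1 × 3/2 box, of the remaining ordinary items, the posts and the loose pieces. It must leave at most K disjoint empty *boxes*, each of height at least 1/2 − ε, of total width at least ν.

A solution proves Theorem 2. By NFDH with the axes exchanged, the debris fits in columns of height 1/2 − ε and total width at most 31Kρ. Filling the boxes with these columns wastes at most ρ per box, and 32Kρ ≤ ν. After undoing the scaling and adding the items set aside, the height is at most (3/2)(1 + 12ε) + 5ε = 3/2 + 23ε.

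We may reflect the model horizontally or vertically. In what follows, coordinates and the words lower, upper and middle refer to the model unless a new position is being described.

## 4. Sliding posts, and the dense case

To *raise* a rectangle is to move it up by 1/2. Leaving any set of lower items in place and raising everything else gives a valid packing.

Let a post have y-range [b, 1 − a], so that a + b < 1/2. Suppose the items below it stay and the items above it are raised. Its x-range is then free of ordinary items in the *channel* [b, 3/2 − a], which has height more than 1. For a wall we set a = b = 0 and say that its height is 1.

**Lemma 4.** Let a small gap separate a post P from a post or wall P′. Leave in place the lower items that x-overlap either of them, and raise the upper ones. Then P can be moved horizontally to any position between the outer edges of P and P′, at a suitable level, without meeting an ordinary item.

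If h(P′) ≥ h(P), the level can be chosen to leave an empty box of height 1/2 over the x-range common to the old and new positions of P.

**Proof.** Let the parameters of P and P′ be a, b and a′, b′. The gap has been cleared, so every ordinary item meeting the region x-overlaps P or P′. Thus the heights from max(b, b′) to 3/2 − max(a, a′) are free. This range has length at least 3/2 − (a + b) − (a′ + b′) ≥ h(P).

If h(P′) ≥ h(P), then b′ ≤ b or a′ ≤ a. In the first case keep the level of P and take the box above it. In the second case raise P and take the box below it. ∎

Suppose a nonempty run of posts is separated from the right wall, and internally, by small gaps only. To *compact* the run, move each post right by the total width of the needles to its right, using Lemma 4. The posts keep disjoint x-ranges and stay in the strip.

Suppose also that the lowest class among these posts has total width at least 4Λ, counting needles. By the second part of Lemma 4, its posts leave boxes of total width at least 0.9(4Λ − λ) ≥ ν.

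**The dense case.** Every gap has length at most N + S < 2λ, so all gaps are small. Raise all upper items and compact all posts. The first post now starts at or after x = S. Put the loose pieces side by side over [0, S], within the y-range of that post's channel. This space is free, since every remaining ordinary item meeting [0, S] x-overlaps the first post.

A class containing a post has total width more than φ(ν), and hence at least 4Λ. So the required boxes exist, and we have a solution.

## 5. Repacking at the end of a large gap

From now on N ≥ ω. The small gaps have total length at most (K + 1)ρ ≤ ω/2, so there is a large gap. Let x₁ be the left end of the first large gap, and let x₂ be the right end of the last. Then x₂ − x₁ ≥ ω/2. We use the following notation.

* T is the post or wall ending at x₁, with parameters a and b.
* X = x₁ + λ, and the *slab* is the interval (x₁, X).
* m is the ordinary item containing the point (X, 1/2) in its interior. Its y-range is [1/2 − β, 1/2 + α], and d = 1/2 − β. If there is no such item, m is a null item with width 0 and α = β = 0.
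* The *stack* is the set of lower items crossing X. They are vertically ordered and have top ≤ d.
* f is the largest top of a stack item with right > 1 − Λ, or 0 if there is none. Such an item is broad, so by (W) it has right > 1 − λ.

Primed symbols denote the mirror-image notions at x₂. In particular, X′ = x₂ − λ.

Every item meeting the slab x-overlaps T or crosses X. So, once raised, the upper items meeting the slab have bottom at least min(3/2 − a, 1 + α).

A *staircase at level z* is a row of loose pieces, in order of non-increasing height, with all tops at height z.

**Lemma 5.** Let Q₀ consist of the stack items up to some level, including all those that x-overlap T. Keep Q₀ and the lower items that x-overlap T in place. Take out the other stack items, and raise everything else.

Then an empty box of width 3ν and height at least 1/2 − ε can be made between X and x₁ + Λ. At most one further change is needed: for some q\* ∈ Q₀, all items with top ≤ bot(q\*) are returned to their places. If the highest item of Q₀ reaches x₁ + Λ, we may take it as q\*.

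**Proof.** For x ≥ X, let G(x) be the largest top of an item of Q₀ with right ≥ x, or 0 if there is none. The function G is non-increasing and takes values in [0, 1/2].

The interval [X, x₁ + Λ] contains 1/(2ε) consecutive intervals of length 3ν. On one of them, say [u, v], we have G(u) − G(v) ≤ ε. If G(v) > 0, let q\* attain G(v), and return the items specified.

Over (u, v), unraised items have top at most G(u). Raised items have bottom at least G(v) + 1/2. The box lies between these two heights. ∎

### 5.1 Sliding a post under m

**Lemma 6.** If T is a post and max(b, f) ≤ a + b − β, there is a solution.

**Proof.** Let y = a + b − β. Apply Lemma 5 with Q₀ equal to the set of stack items with top ≤ y.

The other stack items have left ≥ x₁ and right ≤ 1 − Λ. Put them back at their own levels, shifted right by Λ. They avoid the box, and they lie above all other unraised items to the right of X.

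Now the heights from y to 1 − β are free throughout the slab, and they lie in the channel of T. Also 1 − β − y = h(T). Put T at level y, shifted right by S. Put the loose pieces in the part of its channel that it has vacated. ∎

### 5.2 When m occupies less than half of the remaining width

**Lemma 7.** Let w = w(m), and suppose 2w + 2Λ ≤ 1 − x₁. There is a solution in each of these cases.

* **(a)** T is the wall.
* **(b)** T is a post, f ≤ b, and either m is null or some other ordinary middle item is at least as wide as m.

**Proof.** Put

y = min(1 + α, 3/2 − a) − h(T) = min(α + a + b, 1/2 + b).

Then y ≥ b, and y = α in case (a).

*A special subcase of (b): b + h(m) > 1/2 and w > 2ν.* Here y ≥ d. Raise only the upper items. Put m on top of the other middle item, where a space of height 1/2 has opened.

Put T at level y, shifted right by S, and put the loose pieces in the vacated part of its channel. The box [X, right(m)] × [1/2, 1] is empty and wider than ν. This is a solution. We exclude this subcase from now on.

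*Preparation in case (a).* Call a lower item *full* if it crosses both λ and 1 − λ. A full item x-overlaps every other remaining rectangle, so it has its y-range to itself. Move all full items to the bottom of the packing, shifting up the layers that were beneath them. This keeps lower items lower and does not move any full item up.

A full item wider than 1 − S(h) x-overlaps a needle of height at least h. By (N),

every full item wider than 1 − S(h) has top ≤ 1 − h. (1)

In case (b), no item is called full.

*The common construction.* Call a stack item *long* if it has right > 1 − w − Λ, and *short* otherwise. By hypothesis, long items extend beyond x₁ + Λ + w.

Let q be the highest stack item that is full, or x-overlaps T, or is long with bot < y. Put t = top(q), or t = 0 if there is no such item.

Apply Lemma 5 with Q₀ equal to the stack up to and including q. If q is long, take q\* = q. Take out m as well.

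Pile the removed stack items against the right wall, starting at level t, with the long ones first. The pile ends at or below d.

All piled items had left ≥ x₁. The long ones had bot ≥ y. They also had right ≤ 1 − Λ: in case (a) because they are not full, and in case (b) because y ≥ f. So the long items now start at or after x₁ + Λ, and the short ones at or after x₁ + Λ + w.

Let g be the total height of the long items in the pile. If g > 0, then y < 1/2, so y = α + a + b and

g ≤ d − y = 1/2 − h(m) − a − b. (2)

Place m with its lower left corner at (x₁ + Λ, t + g). It avoids the pile, the box and the unraised items. It remains to check the raised items.

* Suppose q is long. Every raised item over the new x-range of m lay above q. Its bottom is therefore at least t + 1/2 ≥ t + g + h(m).
* Suppose q is short or absent. Then t ≤ b. If b + h(m) ≤ 1/2, then t + g + h(m) ≤ 1/2, using (2) when g > 0. So m is below all raised items. Otherwise w ≤ 2ν, since we excluded the special subcase. Then we put m in the box instead, and a box of width ν remains.

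If q is not full and top(q) > y, shift q right by Λ. This is possible because left(q) ≥ x₁ and right(q) ≤ 1 − Λ, and because no other item to the right of X uses its y-range.

Now every unraised item meeting the slab is full or has top ≤ y.

*Finishing case (b).* Put T at level y, shifted right by S. Put the loose pieces in the vacated part of its channel.

*Finishing case (a).* Push each full item against the right wall. Put all loose pieces in a staircase at level 1 + α, starting at x = 0. A piece of height h has bottom 1 + α − h ≥ y, and it ends at or before x = S(h). By (1), any full item reaching its x-range lies below it. ∎

**Remark.** Apart from the width hypothesis, the proof of case (a) uses only these facts about the packing:

* no item lies in [0, λ] or in [1 − λ, 1];
* the point (λ, 1/2) lies inside the ordinary item m or inside no rectangle;
* stack items with right > 1 − Λ are full;
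* property (1) holds.

We will later apply it to a rearranged model.

## 6. Two items cover the middle line

**Lemma 8.** Suppose m and m′ are distinct, both are wider than 1/3, and w(m) + w(m′) > 1 − λ. Then there is a solution.

**Proof.** There are no posts. Put the items lying in the interval between m and m′ into the debris. By reflection, assume α ≤ α′.

The lower items meeting (0, Λ) x-overlap m, so they have top ≤ d. Keep them at their levels. Those with right > 1 − λ are full, by (W); push them against the right wall. Shift the others right by λ.

Move all other lower items up by d. They now lie between the heights d and d + 1/2, and to the right of Λ.

Raise m, m′ and all upper items. Push m′ against the right wall, and then push m against m′.

Moving m′ causes no collision, because every item meeting (left(m′), 1) x-overlaps m′. For m, all lower items now have top at most d + 1/2, which is the new bottom of m. Every upper item meeting its new x-range x-overlapped m or m′. So that item now has bottom at least 1 + α, the new top of m.

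Put all loose pieces in a staircase at level 1, starting at x = 0. They avoid m because S ≤ 1 − w(m) − w(m′). They avoid the full items by (1), which again follows from (N). Finally, the box [λ, Λ] × [d, d + 1/2] is empty. ∎

## 7. One item spans the only large gap

**Lemma 9.** If m and m′ are the same non-null item, there is a solution.

**Proof.** The only large gap is (x₁, x₂), and m crosses both X and X′. By reflection, assume h(T) ≤ h(T′). Put

y = 1 − h(T) = a + b ≥ max(b, b′).

We may assume that Lemma 6 applies to no reflection of the model.

**Step 1: two alternatives.** After a vertical reflection if necessary, one of the following holds.

* **(A)** α ≥ b′ and β ≥ a′.
* **(B)** Some stack item has top f′, where b′ < f′ ≤ y and β + f′ > a′.

Indeed, if (A) fails, reflect so that β < a′. Then h(T) ≤ h(T′) < 1, so both are posts. Since Lemma 6 fails at T′,

max(b′, f′) > a′ + b′ − β > b′.

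So f′ > b′ and β + f′ > a′. The item defining f′ crosses X′ and has left < λ. It therefore crosses X and x-overlaps T, which gives f′ ≤ b ≤ y.

**Step 2: the items to be moved.** Let Q be the set of stack items with top > y. They lie in [x₁, x₂]. Call an item of Q *spanning* if it crosses X′.

If the lowest item s of Q is spanning and bot(s) < b′, put σ = b′ − bot(s). Otherwise put σ = 0. We claim that

σ ≤ α and σ ≤ 1/2 − a. (3)

In case (B), all of Q lies above height f′ > b′, so σ = 0. Now suppose σ > 0. Then (A) holds, so σ ≤ b′ ≤ α. Since b′ > 0, both T′ and T are posts.

The item defining f, if there is one, x-overlaps T′. Its top is at most b′ ≤ y, so it lies below s. Thus f ≤ bot(s). Since Lemma 6 fails at T, we have a < β + f. Hence σ + a < b′ + β ≤ α + β ≤ 1/2. This proves (3).

Let k be the total height of the non-spanning items of Q. Then

σ + k ≤ d in case (A), and σ + k ≤ d − f′ in case (B). (4)

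This is clear when σ = 0. When σ > 0, those items lie between the heights top(s) and d, and top(s) > b′ ≥ σ.

**Step 3: the gap and the right side.** Raise all upper items and compact the posts to the right of x₂, if there are any. Let e be the total width of the needles to the right of x₂. Then T′ now starts at x₂ + e.

Take out m and the non-spanning items of Q. If σ > 0, move up by σ the item s and all remaining lower items above s that meet (X, X′). All of these lie in [x₁, x₂]. No collision occurs, because a lower item that misses (X, X′) x-overlaps T or T′ and so has top ≤ y.

All spanning items now have bottom at least b′. Push each one right until it ends at x₂ + e. It avoids the other lower items meeting (X, X′), since their y-ranges are disjoint from its own. It avoids those under T′, since they have top ≤ b′.

Pile the non-spanning items of Q from level d + σ, with their right edges at x₂. They start at or after X. If Q is nonempty, then d > b′, so the pile is above all other lower items in its x-range. By (4) it ends at or below height 1.

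Place m with its right edge at x₂ + e and its bottom at

z = max(d + σ + k, b′).

It is above all lower items in its x-range. By (4), z ≤ d + 1/2, so it is below the raised items that it x-overlapped before.

Any other upper item over its new x-range x-overlaps T′. So it remains to check that z + h(m) ≤ 3/2 − a′. This is clear if z = b′. Otherwise (4) gives

* z + h(m) ≤ 2d + h(m) ≤ 3/2 − β in case (A);
* z + h(m) ≤ 2d − f′ + h(m) ≤ 3/2 − β − f′ in case (B).

Both bounds are at most 3/2 − a′.

**Step 4: the left side.** Let S₁ be the total width of the loose pieces taller than T. If T is the wall, there are none. Otherwise put them over [0, S₁], within the y-range of the first post's channel.

Move each post to the left of x₁ by the signed amount

S₁ − (total width of the needles to its left).

These posts keep disjoint x-ranges and start at or after S₁. Lemma 4 supplies their levels, except when T moves right. In that case give T the y-range [y, 1], which lies in its channel.

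Immediately to the right of T, put the other loose pieces in a staircase at level 1 + σ.

Let e₀ be the total width of the needles to the left of x₁. For h ≤ h(T), both T and the pieces of height at least h end at or before

ξ(h) = x₁ − e₀ + S(h) ≤ X.

Consider an item that lies in [x₁, x₂] and x-overlaps no needle of height at least h. Its width is at most x₂ − x₁ − (S(h) − e₀ − e). When it is moved to end at x₂ + e, it therefore starts at or after ξ(h). This has three consequences.

* The item m x-overlaps no needle, so it avoids T and the staircase.
* A spanning item has top > 1 − h(T) in the model. By (N) it x-overlaps no needle of height at least h(T), so it avoids T.
* If a spanning item reaches the x-range of a piece of height h, then by (N) its new top is at most 1 − h + σ. This is the bottom of that piece.

The pile lies to the right of X. All other lower items meeting the slab or the old x-range of T have top ≤ y. By (3), the upper items there have bottom at least 1 + σ. So T and the staircase collide with nothing.

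**Step 5: the boxes.** Suppose T′ is a post. The item m is the widest ordinary middle item. By the choice of ν with respect to (i), every class with a post to the right of m has total width at least 4Λ there. The compaction in Step 3 therefore supplies the boxes.

Suppose T′ is the wall. Then σ = 0, and we may instead place m at level z = d + 1/2. By (W), the non-spanning items of Q had right ≤ 1 − Λ. So the pile starts at or after x₁ + Λ, and the box [X, x₁ + Λ] × [d, d + 1/2] is empty. ∎

## 8. Completing the proof of Theorem 2

The dense case was settled in Section 4. By Lemma 9, we may assume that m and m′ are distinct or that one of them is null. Write w = w(m) and w′ = w(m′). Then w + w′ ≤ x₂ − x₁. By reflection, assume w ≤ w′.

**Case 1: 2w + 2Λ > 1 − x₁.** Since 1 − x₁ ≥ ω/2, both items are broad. Also

right(m′) ≥ x₁ + w + w′ > 1 − 2Λ.

By (W), right(m′) > 1 − λ. So T′ is the wall.

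If 2w′ + 2Λ ≤ 1, apply Lemma 7(a) at the right wall.

Otherwise w′ > 1/2 − Λ. From 2w + 2Λ > w + w′ we get w > w′ − 2Λ, and so w + w′ > 1 − 4Λ. Thus m and m′ are the two widest ordinary middle items. By the choice of ν with respect to (ii), w + w′ > 1 − λ. Lemma 8 applies.

**Case 2: 2w + 2Λ ≤ 1 − x₁.** Lemma 7 applies unless T is a post and f > b holds both in the model and in its vertical reflection.

In that event there are a lower item s and an upper item u that both cross X and 1 − λ, with

b < top(s) ≤ bot(u) < 1 − a.

Consider the rectangle

R = [x₁, 1] × [top(s), bot(u)].

We claim that every item or post meeting the interior of R is contained in R. Its y-range meets that of T, so it starts at or after x₁. It lies neither in [x₁, X] nor in [1 − λ, 1], so it x-overlaps both s and u. It therefore lies between them, which proves the claim.

Reflect the contents of R horizontally. This gives a valid packing. We check the four facts in the Remark after Lemma 7, now at the right wall.

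* No item lies in [1 − λ, 1], because none lay there or in [x₁, X] before. The interval [0, λ] is unaffected.
* The point (1 − λ, 1/2) lies inside m, or inside no rectangle if m is null.
* The broad item s starts in [x₁, X], and x₁ > 10λ. By (W), left(s) ≥ 4Λ, so x₁ ≥ Λ. Hence an item with left < Λ has not been moved. If it is lower and crosses 1 − λ, then it is full by (W).
* Full items have not been moved, so (1) still holds.

Since 2w + 2Λ ≤ 1, Lemma 7(a) gives a solution.

A solution thus exists in every case. By Section 3.3 this proves Theorem 2, and hence Theorem 1. ∎

## References

1. B. Baker, E. Coffman, R. Rivest. Orthogonal packings in two dimensions. *SIAM J. Comput.* 9, 1980.
2. E. Coffman, M. Garey, D. Johnson, R. Tarjan. Performance bounds for level-oriented two-dimensional packing algorithms. *SIAM J. Comput.* 9, 1980.
3. D. Sleator. A 2.5 times optimal algorithm for packing in two dimensions. *Inf. Process. Lett.* 10, 1980.
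4. I. Schiermeyer. Reverse-Fit: a 2-optimal algorithm for packing rectangles. *ESA* 1994.
5. A. Steinberg. A strip-packing algorithm with absolute performance bound 2. *SIAM J. Comput.* 26, 1997.
6. R. Harren, R. van Stee. Improved absolute approximation ratios for two-dimensional packing problems. *APPROX* 2009.
7. R. Harren, K. Jansen, L. Prädel, R. van Stee. A (5/3 + ε)-approximation for strip packing. *WADS* 2011; *Comput. Geom.* 47, 2014.
8. W. Gálvez, F. Grandoni, A. Jabal Ameli, K. Khodamoradi. Approximation algorithms for Demand Strip Packing. *APPROX* 2021.
9. M. Deppert, K. Jansen, A. Khan, M. Rau, M. Tutas. Peak demand minimization via sliced strip packing. *APPROX* 2021.
10. F. Eberle, F. Hommelsheim, M. Rau, S. Walzer. A tight (3/2 + ε)-approximation algorithm for Demand Strip Packing. *SODA* 2025; arXiv:2408.08627.
11. W. Gálvez, F. Grandoni, A. Jabal Ameli, K. Jansen, A. Khan, M. Rau. A tight (3/2 + ε)-approximation for skewed strip packing. *Algorithmica* 85, 2023.
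12. A. Khan, A. Lonkar, A. Maiti, A. Sharma, A. Wiese. Tight approximation algorithms for two-dimensional guillotine strip packing. arXiv:2202.05989.
13. C. Kenyon, E. Rémila. A near-optimal solution to a two-dimensional cutting stock problem. *Math. Oper. Res.* 25, 2000.
14. K. Jansen, R. Solis-Oba. Rectangle packing with one-dimensional resource augmentation. *Discrete Optim.* 6, 2009.
15. W. Gálvez, F. Grandoni, S. Heydrich, S. Ingala, A. Khan, A. Wiese. Approximating geometric knapsack via L-packings. arXiv:1711.07710.
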